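# Channel assignment in subfactorial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fastest known algorithms for Channel Assignment with $n$ vertices and weights at most $\ell$ take time $O^*(n!)$ and $O^*((2\sqrt{\ell+1})^n)$. We show that the base of the exponential need not be polynomial in $\ell$: time $2^{n(\log \ell)^{2/3+o(1)}}$ suffices. For every $\varepsilon>0$ we also obtain time $n^{\varepsilon n}\ell^{O_\varepsilon(1)}$. Thus the problem is subfactorial whenever the weights have $o(n\log n)$ bits. The same conclusion for $O(n\log n)$ bits would give a subexponential algorithm for Subset Sum. Finally, we obtain time $O((2+\varepsilon)^n)$ for every fixed $\ell$, and $(n!)^{1/2+o(1)}$ for arbitrary weights.

## 1. Introduction

An instance of Channel Assignment is a set $V$ of $n$ vertices with symmetric weights $w(u,v)\in\{0,\dots,\ell\}$. An assignment of colors $c:V\to[s]=\{1,\dots,s\}$ is *proper* if $|c(u)-c(v)|\ge w(u,v)$ for all distinct $u,v$. The task is to compute the *span*, the least $s$ admitting a proper assignment. The span is at most $n\ell$, so by binary search it suffices to decide feasibility for a given $s\le n\ell$. Logarithms are binary, and all our algorithms are deterministic.

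### Previous results

For arbitrary weights, the best known bound is $O^*(n!)$, obtained by trying all vertex orders (McDiarmid [1]). For bounded weights, the successive bounds are:

| Source | Time |
|---|---|
| McDiarmid [1] | $O^*((2\ell+1)^n)$ |
| Král' [2] | $O^*((\ell+2)^n)$ |
| Cygan and Kowalik [3] | $O^*((\ell+1)^n)$ |
| Kowalik and Socała [4] | $O^*((2\sqrt{\ell+1})^n)$ |

The central question in [2–4] is whether the base can be made independent of $\ell$. Does the problem behave like graph coloring, or like general constraint satisfaction? Socała [5] excluded time $2^{o(n\log n)}$ under the Exponential Time Hypothesis (ETH), using exponentially large weights.

The October 2026 preprints refuting ETH [6, 7] reopen this question. They do not directly give a subfactorial algorithm, because Channel Assignment has $\Theta(n^2)$ constraints over a large domain. For the general dense problem with $k$ variables and $k$ values, called $k\times k$ Clique, Szeider has proposed keeping the $2^{\Omega(k\log k)}$ lower bound as a hypothesis (see [8, §1.1]).

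### New results

**Theorem A.** For $\ell\ge4$, Channel Assignment can be solved in time
$$2^{O\left(n(\log\ell)^{2/3}(\log\log\ell)^2\right)},$$
where the implied constant is absolute. If $\ell\le n^{O(1)}$, the proper assignments into $[s]$ can also be counted in this time, up to a factor polynomial in $s$.

This lowers the base from $\Theta(\sqrt\ell)$ to $\ell^{o(1)}$. For $\ell=n^{\Theta(1)}$, it improves $2^{\Theta(n\log n)}$ to $2^{n(\log n)^{2/3+o(1)}}$.

**Theorem B.** For every $\varepsilon>0$ there is a constant $C$ such that Channel Assignment can be solved in time $O(n^{\varepsilon n}\ell^{C})$.

In particular, when $\log \ell=o(n\log n)$, time $O(n^{\varepsilon n})$ suffices for every $\varepsilon>0$. Section 8 shows that extending this to $\log\ell=O(n\log n)$ would solve Subset Sum in subexponential time.

Two simpler results cover the ends of the weight range.

**Theorem C.** For every fixed $\ell$ and $\varepsilon>0$, Channel Assignment can be solved in time $O_{\ell,\varepsilon}((2+\varepsilon)^n)$.

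**Theorem D.** For arbitrary weights, Channel Assignment can be solved in time $2^{O(n)}(n\log n)^{n/2}=(n!)^{1/2+o(1)}$, up to a factor polynomial in the input length.

Theorem C gives a base independent of $\ell$, but its leading constant depends on $\ell$. We do not obtain a bound $O^*(c^n)$ that is uniform in $\ell$.

### Method

We reduce the problem to systems in which every Boolean variable belongs to only two predicates. Such systems can be solved in subexponential time (Lemma 1).

That phenomenon is due to [6, 7], and we claim no novelty for Lemma 1. The idea of decomposing an identity matrix is attributed to [6] in [10]. However, the contraction theorem as restated in [9, Theorem A.1] limits arity to the $9/10$ power of the system size, whereas we need almost linear arity. We therefore prove the required version in full. None of our proofs assumes the correctness of those preprints.

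The main new work is the removal of the $\Theta(n^2)$ constraints. For Theorem A, we split any system of difference constraints into few products of very small systems (Lemma 3). For Theorem B, we certify properness with $O(\log n)$ bits per vertex even when the colors are huge (Lemma 6). We then compress the remaining comparisons (Lemmas 4 and 5).

## 2. Counting with few large predicates

For $d\ge2$, put $\gamma(d)=(\log d)^3/\sqrt d$.

**Lemma 1.** Let $K=2^d$ and $\Delta\ge K^2$. Suppose we have at most $K$ predicates, each on at most $\Delta$ Boolean variables, and every variable belongs to exactly two predicates. The satisfying assignments can be counted in time $2^{O(\gamma(d)K\Delta)}$, where one predicate evaluation counts as one step.

*Proof.* We may assume that $d$ exceeds a suitable absolute constant, since otherwise brute force suffices.

**Step 1: a regular system.** Name the predicates by $\alpha\in\mathbb F_2^d$, adding trivially true ones if needed. Give each predicate its own copy of each of its variables.

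Introduce $K$ new predicates, named by $\beta\in\mathbb F_2^d$. For each pair of old predicates, distribute their common variables as evenly as possible among the new predicates. A new predicate requires the two copies of each variable assigned to it to be equal.

An old predicate and a new predicate share at most $\Delta/K+K\le2\Delta/K$ copies. Add dummy variables, forced to zero, until every such pair shares exactly $p=\lfloor2\Delta/K\rfloor$ variables. The variable set is now
$$E=\mathbb F_2^d\times\mathbb F_2^d\times[p],\qquad m:=|E|\le2K\Delta .$$
Write $\alpha(e),\beta(e)$ for the first two coordinates of $e\in E$. We must compute
$$Z=\sum_{x\in\{0,1\}^E}F(x)G(x),$$
where $F$ is the product of the old predicates and $G$ is the product of the new ones.

**Step 2: determinants.** Let $\Omega=E\times\{0,1\}$. For an $\Omega\times\Omega$ matrix $M$ and $x,y\in\{0,1\}^E$, let $M[x,y]$ be the $E\times E$ matrix with entries $M_{(e,x_e),(f,y_f)}$. Define
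$$Z(M)=\sum_{x,y}F(x)G(y)\det M[x,y].$$
For the identity matrix, the determinant is $1$ if $x=y$ and $0$ otherwise. Hence $Z=Z(\mathrm{Id})$.

Label row $(e,\tau)$ by $\alpha(e)$, and column $(f,\tau)$ by $\beta(f)$.

**Step 3: decomposing the identity.** Let $r=\lceil\sqrt{2d\ln d}\,\rceil$. We construct rational matrices with $\mathrm{Id}=B+R$ such that:

- a nonzero entry of $B$ has row and column labels at Hamming distance at most $r$;
- $\rho:=\operatorname{rank}R\le4m/d$.

Group the elements $((\alpha,\beta,i),\tau)$ of $\Omega$ by the triple $(\delta,i,\tau)$, where $\delta=\alpha+\beta$. There are $2m/K$ classes, each of size $K$. Within a class, index rows and columns by their labels. The identity then becomes the translation matrix $P_\delta$, whose $(\alpha,\beta)$ entry is $1$ exactly when $\alpha+\beta=\delta$.

Let $k$ be the Hamming weight of $\delta$. Let $A$ be the sum of the $k$ translation matrices that each flip one bit in the support of $\delta$. The characters $\alpha\mapsto(-1)^{\xi\cdot\alpha}$ form a common eigenbasis of $A$ and $P_\delta$. If the supports of $\xi$ and $\delta$ share $\nu$ positions, the respective eigenvalues are $k-2\nu$ and $(-1)^\nu$.

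By interpolation, choose a polynomial $\phi$ of degree at most $r$ with $\phi(k-2\nu)=(-1)^\nu$ for all integers $\nu$ satisfying $|\nu-k/2|\le r/2$. The matrix $\phi(A)$ only joins labels at distance at most $r$. By Hoeffding's inequality, $P_\delta-\phi(A)$ annihilates all but at most
$$2Ke^{-r^2/(2d)}\le2K/d$$
characters. Taking $B=\phi(A)$ within each class, and zero between classes, gives the decomposition.

**Step 4: interpolation.** Let $b=\lceil\log d\rceil$ and $q=\lfloor d/b\rfloor$. Fix $q$ disjoint sets of $b$ coordinates, and write $\alpha^{(j)}$ for the restriction of $\alpha$ to the $j$th set. Obtain $B(t)$ by multiplying each entry of $B$ with labels $\alpha,\beta$ by
$$\prod_{j\in[q]:\ \alpha^{(j)}\ne\beta^{(j)}}(1-t/j).$$
The entries of $B(t)$ have degree at most $r$. Thus $z(t)=Z(B(t)+R)$ has degree at most $rm$, and $z(0)=Z$.

Put $\mu=\lfloor rm/q\rfloor+1$. By the Chinese remainder theorem, it suffices to compute $z(t)\bmod(t-j)^\mu$ for each $j\in[q]$.

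**Step 5: one residue.** Fix $j$ and write
$$B(t)+R=B(j)+Q(t),\qquad Q(t)=R+(t-j)C(t),$$
where $C(t)$ is a polynomial matrix. By multilinearity in the rows, a minor of $Q(t)$ of order $a\ge\rho$ is divisible by $(t-j)^{a-\rho}$.

Use the expansion
$$\det (B(j)+Q(t))[x,y]=\sum_{|I|=|J|}\pm\det\big(Q(t)[x,y]_{I,J}\big)\det\big(B(j)[x,y]_{E\setminus I,\,E\setminus J}\big),$$
whose signs depend only on $I,J\subseteq E$. Only terms with $|I|<\mu+\rho$ contribute to the residue. Enumerate these $I,J$ together with $x|_I$ and $y|_J$. Since $\mu+\rho=O(m(\log d)^{3/2}/\sqrt d)$, the number of choices is at most
$$\Big(\sum_{a<\mu+\rho}\binom{2m}{a}\Big)^2=2^{O(\gamma(d)m)}.$$

Each choice fixes the first determinant. The second determinant has a block structure, because $B(j)$ vanishes wherever $\alpha^{(j)}\ne\beta^{(j)}$. There are $2^b$ blocks, each with at most $m/2^b\le m/d$ rows and at most as many columns. If some block is not square, the determinant is zero. Otherwise it is the product of the block determinants, with a sign depending only on $I,J$.

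The function $F$ factors over the row blocks, and $G$ factors over the column blocks. The sum over the remaining bits of $x,y$ is therefore a product of $2^b$ independent sums. Each has at most $4^{m/d}$ terms, and we evaluate it directly.

The entries of all our matrices have a common denominator of $m^{O(1)}$ bits, so each arithmetic operation and determinant takes time $m^{O(1)}$. The total time is $2^{O(\gamma(d)m)}$. ∎

## 3. Splitting a system of difference constraints

A *difference system* on an $n$-element set $V$ is a loopless directed graph, with at most one arc between any two vertices, and an integer $a_{uv}$ for each arc $uv$. The *slack* of an arc at $x\in\mathbb Z^V$ is
$$\sigma_{uv}(x)=x_v-x_u-a_{uv}.$$
A *solution* is a point at which all slacks are nonnegative.

Fix an integer $h\ge2$. Given $x$, *list* at each vertex the $h$ entering arcs of least slack and the $h$ leaving arcs of least slack. If there are fewer than $h$ arcs of one kind, list them all. Break ties by a fixed order of the arcs, and regard the lists as sets.

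The next lemma says that these lists carry only $O(\log h)$ bits per vertex. For $h=1$, the argument is familiar from tropical hyperplane arrangements (cf. [11]).

**Lemma 2.** As $x$ ranges over $\mathbb Z^V$, at most $(e(h+1))^{2n}$ families of lists occur.

*Proof.* Implement the tie-breaking by small fixed perturbations of the $a_{uv}$. Let $L(x)$ be the union of the entering lists. Its in-degrees do not depend on $x$. Among all arc sets with these in-degrees, it uniquely minimizes the total slack at $x$.

Suppose that $L(x)\ne L(y)$ and that they have the same out-degrees. The total slack of $L(x)$ minus that of $L(y)$ is then the same at every point, since all variables cancel. But this difference is negative at $x$ and positive at $y$, a contradiction.

So $L(x)$ is determined by its out-degrees. These sum to at most $hn$, giving at most $\binom{hn+n}{n}\le(e(h+1))^n$ possibilities. The leaving lists are symmetric. ∎

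A *box* is a product of integer intervals.

**Lemma 3 (splitting).** The solutions of a difference system in $\{0,\dots,2^h-1\}^V$ can be covered by $h^{O(n)}$ disjoint boxes with the following property. Each box comes with a partition of $V$ into groups of at most $h$ vertices, and every constraint between different groups holds throughout the box. The boxes and partitions can be computed in time $h^{O(n)}$ times a polynomial in the input length.

*Proof.* For $0\le i\le h$, let $x^{(i)}$ be $x$ with each coordinate rounded down to a multiple of $2^i$. Let $G_i(x)$ be the undirected graph on $V$ formed by the arcs with $\sigma(x^{(i)})<2^{i+1}$. For every arc,
$$|\sigma(x)-\sigma(x^{(i)})|<2^i,\qquad |\sigma(x^{(i+1)})-\sigma(x^{(i)})|\le2^i.$$
Consequently:

- **(a)** $G_i(x)\subseteq G_{i+1}(x)$.
- **(b)** Every arc with slack at most $2^i$ belongs to $G_i(x)$. Every arc of $G_i(x)$ has slack less than $3\cdot2^i$.

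Call a connected component *large* if it has more than $h$ vertices.

**Algorithm.** Start at level $h$ with the full box and all vertices active. At level $i$, each active vertex ranges over a dyadic interval of length $2^i$. Thus the subgraph of $G_i(x)$ on the active vertices is the same throughout the box. Proceed as follows.

1. Discard the box if it contains no solution. Bellman–Ford tests this in polynomial time.
2. Make each component of the active subgraph that is not large into a group, and deactivate it.
3. If $i=0$, make each remaining active vertex a singleton group, and deactivate it.
4. If no active vertex remains, output the box. Otherwise halve the intervals of all active vertices, and recurse at level $i-1$ on each of the at most $2^n$ resulting boxes.

**Correctness.** The output boxes are disjoint and cover all solutions. Consider an arc between different groups, at the first level where one of its ends is deactivated. If its ends lie in different components, then (b) shows that its slack is positive throughout the box. Otherwise $i=0$ and both ends have fixed values. The constraint then holds because the box contains a solution.

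Every call that survives step 1 leads to an output. It therefore remains only to bound the number of outputs.

**Counting the outputs.** Fix an output box and a solution $x$ in it. Let $i_v$ be the level at which $v$ was deactivated, and put $y_v=\lfloor x_v/2^{i_v}\rfloor$. The pairs $(i_v,y_v)$ determine the box. By (a) and downward induction on $i$:

- **(c)** For $1\le i\le h$, we have $i_v<i$ exactly when $v$ lies in a large component of $G_i(x)$.

Define an auxiliary digraph $J$. Put $v\to u$ if $i_v<h$ and some arc between $u$ and $v$ is listed at $v$ and has slack less than $6\cdot2^{i_v}$.

*Claim 1. If $v\to u$, then the levels and $y_u$ leave at most 11 possibilities for $y_v$.*

If $i_v+3\le h$, the arc belongs to $G_{i_v+3}(x)$ by (b). By (c), both $v$ and $u$ lie in a large component of this graph, so $i_u\le i_v+2$. That inequality is automatic if $i_v+3>h$.

Thus $y_u$ locates $x_u$ in an interval of length at most $4\cdot2^{i_v}$. The slack lies in $[0,6\cdot2^{i_v})$, so $x_v$ lies in a known interval of length at most $10\cdot2^{i_v}$. This proves the claim.

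*Claim 2. A strongly connected component $S$ of $J$ with no outgoing arcs either is a single vertex of level $h$ or has more than $h$ vertices.*

Vertices of level $h$ have no outgoing arcs. So suppose that all levels in $S$ are below $h$ and that $|S|\le h$. Choose $v\in S$ of minimum level, and put $\theta=6\cdot2^{i_v}$.

Consider any arc of slack less than $\theta$ incident with some $u\in S$. If it were not listed at $u$, then $h$ arcs listed at $u$ would have slack less than $\theta$. Their other ends would all lie in $S$, giving $|S|\ge h+1$. Hence the arc is listed, and its other end lies in $S$.

By (b), $S$ therefore contains the component of $v$ in $G_{i_v+1}(x)$. That component is large by (c), a contradiction. This proves the claim.

Choose one root in each strongly connected component with no outgoing arcs. Give every other vertex a pointer along a shortest path in $J$ to a root. The box is determined by the following data.

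| Data | Number of possibilities, at most |
|---|---|
| Levels | $(h+1)^n$ |
| Lists (Lemma 2) | $(e(h+1))^{2n}$ |
| Roots and pointers | $(2h+1)^n$ |
| Values $y_v$ at roots | $(2^h)^{n/h}=2^n$ |
| Other values $y_v$ (Claim 1) | $11^n$ |

The fourth line uses Claim 2 and the fact that $y_v=0$ at level $h$. The product is $h^{O(n)}$. ∎

## 4. Proof of Theorem A

Put
$$h=\lceil\log\ell\rceil,\qquad d=\lceil h^{2/3}(\log h)^2\rceil,\qquad K=2^d.$$
Then $h\le K$ and $h\gamma(d)=O(d)$. We prove the bound $2^{O(dn)}$.

If $n<K^3$, the $O^*(n!)$ algorithm already meets this bound. So assume $n\ge K^3$, which holds for all large $n$ when $\ell\le n^{O(1)}$. We show how to count the proper assignments.

### Short lists

First consider a set $X\subseteq V$ in which each vertex $v$ has a list of allowed colors inside a known interval $o_v+\{0,\dots,2^h-1\}$. Assume that list membership can be tested in polynomial time. We count the proper list assignments of $X$ in time $2^{O(dn)}$.

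Number the vertices. An assignment $c$ sorts $X$ by the pairs $(c(v),v)$. Cut this order into at most $K/2$ consecutive *blocks* of size $\lceil2n/K\rceil$, the last possibly smaller. Enumerate the at most $K^n$ ordered partitions with these block sizes.

For a fixed partition, impose
$$c(v)-c(u)\ge\max\{w(u,v),\mathbf 1_{v<u}\}$$
whenever the block of $u$ precedes the block of $v$. These inequalities say exactly that $c$ induces the chosen partition and is proper between different blocks. They form a difference system in the variables $x_v=c(v)-o_v$.

Apply Lemma 3. For each box, pack its groups greedily into *bins*, closing a bin once it has at least $2n/K$ vertices. There are at most $K/2$ bins. Since $h\le n/K$, every block and every bin has at most $3n/K$ vertices.

Write each $x_v$ with $h$ bits, and use two kinds of predicates:

- A block predicate checks the lists, the box bounds, and properness within its block.
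- A bin predicate checks the difference constraints within its groups.

All other constraints hold throughout the box. Each bit belongs to exactly one predicate of each kind, so Lemma 1 applies with $\Delta=3nh/K\ge K^2$. Summing over partitions and boxes counts each assignment once, in time
$$K^n\,h^{O(n)}\,2^{O(\gamma(d)nh)}=2^{O(dn)}.$$

### Arbitrary span

Cut $[s]$ into $T$ consecutive *windows* of $2^h$ colors, the last possibly shorter. Add empty windows numbered $0$ and $T+1$. Vertices whose window numbers differ by at least two cannot conflict.

Call a window *light* if it receives at most $n/h$ vertices, and *heavy* otherwise. Every assignment has fewer than $h$ heavy windows.

A state $(j,S,\varphi)$ consists of a window $j$, a proper assignment $\varphi$ of at most $n/h$ vertices into that window, and a set $S$ disjoint from $\operatorname{dom}\varphi$. Its value is the number of proper extensions of $\varphi$ to $S\cup\operatorname{dom}\varphi$ that put $S$ in earlier windows. There are at most $3^n(2^h)^{n/h}=6^n$ states per window. The state $(0,\emptyset,\emptyset)$ has value $1$, and the answer is the value of $(T+1,V,\emptyset)$.

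To compute the value of $(j',S',\varphi')$, classify the extensions by their last light window $j<j'$. Enumerate:

1. a state $(j,S,\varphi)$ with $1\le j'-j\le h$, with $S\cup\operatorname{dom}\varphi\subseteq S'$, and with $\varphi\cup\varphi'$ proper;
2. a distribution of $X=S'\setminus(S\cup\operatorname{dom}\varphi)$ among the windows strictly between $j$ and $j'$ that makes all of them heavy.

There are at most $h^n$ distributions. For each one, counting the proper assignments of $X$ compatible with $\varphi$ and $\varphi'$ is a short-list problem. Multiply this count by the value of $(j,S,\varphi)$, and sum over all choices. The product is valid because window $j$ separates $S$ from all later vertices.

This takes $(T+1)h^{O(n)}$ short-list computations. Always $T\le s$, and $T\le n$ when $s\le n\ell$. Theorem A follows. ∎

## 5. Choosing compatible rows from tables

For Theorem B, the colors are too long to be used as variables in Lemma 1. We instead work with tables of partial assignments.

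The first tool turns coordinatewise comparison into equality. It is Bentley's multidimensional divide and conquer [12].

**Lemma 4.** Let $A,B$ be lists of points in $\mathbb Z^D$ with $|A|+|B|\le2^L$, and let $t=\binom{L+D}{D}$. One can compute at most $t$ pairs of labelings $(\phi,\psi)$ of $A$ and $B$ such that
$$a\le b\text{ coordinatewise}\iff\phi(a)=\psi(b)\text{ for at least one pair}.$$
The time is $t2^L$ times a polynomial in $L$, $D$ and the coordinate length.

*Proof.* Use a recursion with parameters $(L,D)$, stopping when either is zero. Sort the points by coordinate $D$, putting points of $A$ first in ties, and split them into two halves. Make the following calls, omitting empty ones:

- one call on each half, with parameters $(L-1,D)$, marked H;
- one call on the $A$-points of the lower half and the $B$-points of the upper half, with parameters $(L,D-1)$, marked C.

Two points $a\in A$ and $b\in B$ reach a common call with $D=0$ exactly when $a\le b$.

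The marks on the path to a call form its *word*. Calls with the same word have disjoint point sets, and at most $t$ words end at $D=0$. For each such word, label a point by the call containing it. Give each point in no such call a label used nowhere else.

Every word is a prefix of one of the $t$ words with $L$ letters H and $D$ letters C. This gives the time bound. ∎

The second tool handles equality constraints with arbitrarily long labels. Its proof is in the spirit of the conditioning arguments used in correlation rounding (cf. [13]).

**Lemma 5.** Fix $K=2^d\ge4$. Let $T_1,\dots,T_K$ be tables with at most $N$ rows each. For $i\ne j$, let $\phi_{ij}$ label the rows of $T_i$. One can decide whether there are rows $r_i\in T_i$ with
$$\phi_{ij}(r_i)=\phi_{ji}(r_j)\qquad\text{for all }i\ne j$$
in time $O_K\big(N^{O(K\sqrt{\gamma(d)})}\big)$, up to a polynomial in the label length. The constant in the exponent is absolute.

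*Proof.* Put $\eta=\sqrt{\gamma(d)}$, and suppose that $(r_i)$ is a solution. We show that fixing a few of its rows makes all remaining labels short.

For a set $P$ of indices and $i\notin P$, let $T_i^P$ consist of the rows of $T_i$ compatible with every $r_j$, $j\in P$. For distinct $i,j\notin P$, let $p_{ij}>0$ be the fraction of rows of $T_i^P$ whose $\phi_{ij}$-label is $\phi_{ij}(r_i)$.

Start with $P=\emptyset$. While some $j\notin P$ satisfies
$$\sum_{i\notin P\cup\{j\}}\log(1/p_{ij})>\frac{\log N}{\eta},$$
add it to $P$. This multiplies each remaining $|T_i^P|$ by $p_{ij}$. The potential $\sum_{i\notin P}\log|T_i^P|$ starts at no more than $K\log N$ and stays nonnegative. Hence the process ends with $|P|\le\eta K$.

For distinct $i,j\notin P$, now put
$$b_{ij}=\min\{\lceil\log(1/p_{ij})\rceil,\lceil\log(1/p_{ji})\rceil\}.$$
At most $1/p$ labels can have relative frequency at least $p$. So the solution's label for the pair $\{i,j\}$ is among the $2^{b_{ij}}$ most frequent labels for that pair in one of $T_i^P,T_j^P$. The stopping condition gives
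$$\sum_i b_{ij}\le\frac{\log N}{\eta}+K\qquad\text{for each }j\notin P.\tag{1}$$

The algorithm enumerates $P$ and mutually compatible rows for its indices. It also enumerates lengths $b_{ij}\le\lceil\log N\rceil$ satisfying (1), and one of the two tables for each remaining pair. There are $O_K(N^{\eta K+1})$ choices in total.

For each choice, give the pair $\{i,j\}$ exactly $b_{ij}$ Boolean variables. They name one of the $2^{b_{ij}}$ most frequent labels in the chosen table, and unused names are rejected. The predicate for $i\notin P$ says that some row of $T_i^P$ has all the named labels.

Any satisfying assignment yields a solution. Conversely, if a solution exists, the choice constructed above is satisfiable. Every variable belongs to two predicates, so Lemma 1 applies with $\Delta=(\log N)/\eta+K^2$. It takes time $O_K(N^{O(\eta K)})$ per choice. ∎

## 6. Proof of Theorem B

If $\ell>n^n$, the factorial algorithm takes time polynomial in $\ell$. Assume therefore that $\ell\le n^n$, so that $\log s=O(n\log n)$.

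### Short certificates of properness

A *record* for a vertex $v$ is either the symbol "root" or a pair $(u,I)$, where $u\ne v$ and
$$I=\pm\big(w(u,v)+\{a2^i,\dots,(a+1)2^i-1\}\big),\qquad 0\le a<2n,\quad0\le i\le\log s,$$
with $a,i$ integers. An assignment *obeys* the record $(u,I)$ if $c(v)-c(u)\in I$. Each vertex has only $n^{O(1)}$ possible records.

A *certificate* for $B\subseteq V$ is a choice of records for its vertices such that:

- the pointers $v\to u$ form a rooted tree on $B$;
- every integer assignment of $B$ obeying the records is proper.

The empty set has the empty certificate. Certificates can be recognized in polynomial time. Indeed, the possible values of $c(v)-c(u)$ form an integer interval, obtained by adding the signed intervals along the tree path from $u$ to $v$.

**Lemma 6.** Every proper assignment $c:B\to[s]$ obeys some certificate for $B$.

*Proof.* Give each pair the weight $\sigma_{uv}=|c(u)-c(v)|-w(u,v)\ge0$. Take a minimum spanning tree for these weights and root it.

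For a tree edge of weight $\sigma$, choose the least $i\ge0$ such that $a=\lfloor\sigma/2^i\rfloor<2n$. Give the child the corresponding record, with the sign that $c$ obeys. If $i=0$, the interval is a single point. Otherwise $\sigma\ge n2^i$. In both cases, the interval has diameter at most $\sigma/n$.

Let $c'$ obey these records, and take distinct $u,v\in B$. Since the tree is minimum, each edge on the path from $u$ to $v$ has weight at most $\sigma_{uv}$. The path has fewer than $n$ edges. Thus $c'(v)-c'(u)$ differs from $c(v)-c(u)$ by at most $\sigma_{uv}$, and $|c'(v)-c'(u)|\ge w(u,v)$. ∎

### Few candidates for each piece

Fix a large constant $K=2^d$, put $k=K/2$, and assume $n\ge K$.

Suppose a proper assignment into $[s]$ exists, and choose one, $c$, minimizing $\sum_vc(v)$. No color above $1$ can be lowered by one. Thus every $v$ with $c(v)>1$ has a parent $u$ with $w(u,v)>0$ and
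$$c(v)=c(u)+w(u,v).$$
Attach the vertices of color $1$ to an artificial root of color $1$, all of whose weights are zero. This gives a tree with $n$ edges.

A depth-first tour of the tree has $2n$ steps, and a step from $u$ to $v$ changes the color by $\pm w(u,v)$. Cut the tour into $k$ segments of at most $\lceil2n/k\rceil$ steps. Let the *piece* $V_i$ consist of the vertices of $V$ first entered in segment $i$, and let $z_i$ be the color at the start of that segment.

Separately, sort the vertices by color and cut the order into $k$ *blocks* $B_1,\dots,B_k$ of size at most $\lceil n/k\rceil$.

The algorithm enumerates the pieces and blocks, subject to these size bounds, and the numbers $z_i$. There are at most $k^{2n}s^k$ choices.

Given a choice, it generates candidate assignments of $V_i$ as follows. Try every vertex sequence with at most $\lceil2n/k\rceil$ steps, allowing the artificial root, and every choice of signs for its steps. Propagate colors from $z_i$, giving each vertex its color at the first visit. Retain the restriction to $V_i$ if all of $V_i$ receives colors in $[s]$.

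This produces $n^{O(n/k)}$ candidates. For the correct choice, they include $c|_{V_i}$.

### The tables

Build one table for each piece and one for each block.

- A row for $V_i$ is a candidate assignment of $V_i$, together with a record for each of its vertices.
- A row for $B_j$ is a certificate for $B_j$.

Each of these $K$ tables has at most $N=n^{O(n/k)}$ rows, with an absolute constant in the exponent. We seek one row from each table such that:

1. the rows for $V_i$ and $B_j$ give the same records to $V_i\cap B_j$;
2. the combined assignment obeys all records;
3. $c(v)-c(u)\ge w(u,v)$ whenever the block of $u$ precedes the block of $v$.

Conditions 1 and 2 imply properness within blocks, and condition 3 implies properness between blocks. Conversely, Lemma 6 shows that a feasible instance has such rows for the correct choice of pieces, blocks and starting colors.

Condition 1 is an equality of labels. Pairs of block tables need no constraint, so we give them constant labels.

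Each requirement in conditions 2 and 3 concerns two vertices. Call $v$ its *owner* if $v$ holds the record or, for condition 3, lies in the later block. If both vertices are in one piece, delete the rows that violate the requirement. Otherwise, the row of the owner's piece confines the other vertex's color to an interval.

After intersecting these intervals, each row for a piece specifies bounds $\mathrm{lo}(u)\le c(u)\le\mathrm{hi}(u)$ for every vertex $u$ outside that piece. Rows for $V_i$ and $V_j$ are compatible exactly when each row's colors satisfy the other's bounds. This is a coordinatewise comparison of two vectors, one determined by each row, in dimension $2(|V_i|+|V_j|)\le2n$.

Apply Lemma 4 to each pair of pieces. Since $\log N=O(n\log n)$, it gives $(\log n)^{O(n)}$ pairs of labelings. Enumerate one pair of labelings for each pair of pieces. Only equality constraints remain, so Lemma 5 applies.

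Up to factors polynomial in $n$ or depending only on $K$, the total time is
$$k^{2n}\,s^k\,(\log n)^{O(K^2n)}\,N^{O(K\sqrt{\gamma(d)})}
\;\le\;\ell^k\,n^{O(\sqrt{\gamma(d)})\,n+o(n)}.$$
The constant multiplying $\sqrt{\gamma(d)}$ is absolute, and $\gamma(d)\to0$. Choosing $d$ sufficiently large in terms of $\varepsilon$ proves Theorem B. ∎

## 7. Fixed weights and arbitrary weights

### Proof of Theorem C

We use the fact that, for all fixed $k$ and $\delta>0$, $k$-SAT on $N$ variables can be solved in time $O(2^{\delta N})$ [6, 7].

This also follows from Lemma 1. For any $\delta'>0$, the sparsification lemma [14] reduces a $k$-CNF, in time $O^*(2^{\delta'N})$, to a disjunction of at most $2^{\delta'N}$ $k$-CNFs with boundedly many occurrences per variable. For each of these, use one variable per occurrence. Distribute the clause checks evenly among $K/2$ predicates, and the consistency checks among another $K/2$. Then take $K$ large.

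Now fix $\ell$ and a large integer $g$. Cut $[s]$ into at most $n$ windows of $\ell$ colors. For a proper assignment, let $H$ be the set of windows receiving more than $n/g$ vertices. Then $|H|<g$.

For some $j\in[g]$, the windows at distance exactly $j$ from $H$ receive at most $n/g$ vertices in total. Call these *boundary* windows, the closer ones *inner*, and the farther ones *outer*. If $H$ is empty, all windows are outer. There are at most $2g$ boundary windows and at most $2g^2$ inner windows. A vertex in an inner window cannot conflict with one in an outer window.

Enumerate $H$, $j$, and the proper partial assignment into the boundary windows. There are at most $n^{O(g)}\beta^n$ choices, where $\beta=(2eg^2\ell)^{1/g}$. For every subset $X$ of the remaining vertices, answer two questions.

1. *Can $X$ be properly assigned to the inner windows, compatibly with the boundary?* The number of available colors is constant. So this is a bounded-width SAT instance with $O(n)$ variables, solvable in time $O(2^{\delta n})$ for any fixed $\delta>0$.

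2. *Can $X$ be properly assigned to the outer windows, compatibly with the boundary, with at most $n/g$ vertices per window?* Scan the windows, storing the set of vertices used so far and the assignment in the current window. This answers the question for all $X$ together in time $O^*(2^n\beta^{2n})$.

Accept if some $X$ passes the first test and its complement among the remaining vertices passes the second. The total time is $n^{O(g)}2^{(1+\delta)n}\beta^{3n}$. Since $\beta\to1$ as $g\to\infty$, the theorem follows. ∎

### Proof of Theorem D

Assume $n\ge2$. For an ordering $\pi$ of a vertex set, define recursively
$$a_\pi(v)=\max\big(\{0\}\cup\{a_\pi(u)+w(u,v):u\text{ precedes }v\}\big).$$
We claim that $s$ is feasible exactly when there are a partition $V=X\sqcup Y$ with $|X|=\lfloor n/2\rfloor$ and orderings $\pi$ of $X$ and $\tau$ of $Y$ such that
$$a_\pi(u)+w(u,v)+a_\tau(v)\le s-1\qquad(u\in X,\ v\in Y).\tag{2}$$

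Given a proper assignment, let $\pi$ list its lower half in nondecreasing order of color, and let $\tau$ list its upper half in nonincreasing order. Induction gives $c(u)\ge1+a_\pi(u)$ on $X$ and $c(v)\le s-a_\tau(v)$ on $Y$. These imply (2). Conversely, if (2) holds, then $c(u)=1+a_\pi(u)$ on $X$ and $c(v)=s-a_\tau(v)$ on $Y$ is a proper assignment into $[s]$.

For fixed $X$, condition (2) is the coordinatewise comparison
$$\Big(\max_{u\in X}\{a_\pi(u)+w(u,v)\}\Big)_{v\in Y}\le\big(s-1-a_\tau(v)\big)_{v\in Y}.$$
Each side ranges over at most $D!$ points in dimension $D=\lceil n/2\rceil$. Apply Lemma 4 with $L=\lceil\log(2\cdot D!)\rceil$, and look for equal labels by sorting. Since $\binom{L+D}{D}\le(O(\log n))^D$, the time over all $X$ is $2^{O(n)}(n\log n)^{n/2}$, up to a polynomial factor. ∎

## 8. The remaining barrier is Subset Sum

Socała's reductions from Family Intersection through Common Matching Weight [5, Sections 2.2 and 3] have the following special case. Given $f:[N]\times[2]\to\mathbb N$ and $g:[1]\times[2]\to\mathbb N$, they construct in polynomial time a Channel Assignment instance with $O(N/\log N)$ vertices. It is feasible exactly when some sum $\sum_if(i,\sigma(i))$, with $\sigma:[N]\to[2]$, equals a value of $g$. Its weights are at most $N^{O(1)}$ times the largest input value.

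Take $f(i,1)=a_i$ and $f(i,2)=0$, and let both values of $g$ be the target. This encodes Subset Sum on $a_1,\dots,a_N$. If the numbers have $O(N)$ bits, then after padding with isolated vertices we have
$$n=\Theta(N/\log N),\qquad \log\ell=O(n\log n).$$

Consequently, time $O(n^{\varepsilon n})$ for every $\varepsilon>0$ on weights of $O(n\log n)$ bits would solve these Subset Sum instances in time $O(2^{\varepsilon N})$ for every $\varepsilon>0$. A bound $O^*(c^n)$ for arbitrary weights would solve them in time $2^{O(N/\log N)}$. We know of no such algorithms: the $2^{N/2}$ barrier for Subset Sum was broken only recently [15]. Theorem B thus covers every asymptotically smaller weight length than the one at which this obstacle appears.

Whether $O^*(c^n)$ is achievable for polynomially bounded weights remains open.

## References

1. C. McDiarmid. On the span in channel assignment problems: bounds, computing and counting. *Discrete Math.* 266 (2003), 387–397.
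2. D. Král'. An exact algorithm for the channel assignment problem. *Discrete Appl. Math.* 145 (2005), 326–331.
3. M. Cygan and Ł. Kowalik. Channel assignment via fast zeta transform. *Inf. Process. Lett.* 111 (2011), 727–730.
4. Ł. Kowalik and A. Socała. Assigning channels via the meet-in-the-middle approach. arXiv:1407.7161.
5. A. Socała. Tight lower bound for the channel assignment problem. arXiv:1407.7162.
6. OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.
7. Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint hexagon:2610.00577, October 2026.
8. H. Molter. Running-time lower bounds under FPT ≠ W[1]. arXiv:2611.26080.
9. *Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers.* arXiv:2612.05927.
10. *Finding hypercliques faster than brute force.* arXiv:2611.05082.
11. M. Develin and B. Sturmfels. Tropical convexity. *Doc. Math.* 9 (2004), 1–27.
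12. J. L. Bentley. Multidimensional divide-and-conquer. *Commun. ACM* 23 (1980), 214–229.
13. P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. *SODA* 2012.
14. R. Impagliazzo, R. Paturi and F. Zane. Which problems have strongly exponential complexity? *J. Comput. Syst. Sci.* 63 (2001), 512–530.
15. *Subset Sum via partial match.* arXiv:2610.10446.
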